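\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Ew}{\operatorname{Ew}}
\newcommand{\veps}{\varepsilon}

\title[Long cycles of random permutations]{A universal Poisson--Dirichlet law for the long cycles of random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

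\begin{document}

\begin{abstract}
We derive the Poisson--Dirichlet law for long cycles from a local regularity condition on the effect of transposing two neighbouring vertices of a bounded degree graph. On arbitrary graphs we obtain the law for correlations between distant points, provided connections in the local limit decay. On expanders we obtain it for the cycle lengths themselves, with no further assumption. In particular, Schramm's theorem on random transpositions holds for the interchange process on every bounded degree expander, at every time and for every cycle weight $\theta>0$. This includes T\'oth's representation of the quantum Heisenberg ferromagnet. The results also cover Mallows type models built from a graph distance, and $\mu$ random permutations with an irreducible density.
\end{abstract}

\maketitle

\section{Introduction}

The cycles of a uniformly random permutation of $[n]:=\{1,\dots,n\}$ are well understood at both ends of the scale. The numbers of cycles of fixed lengths converge to independent Poisson variables. If $L_1\ge L_2\ge\cdots$ are the cycle lengths divided by $n$, then $\mathbf L_n:=(L_1,L_2,\dots)$ converges to the Poisson--Dirichlet law $PD(1)$. Here $PD(\theta)$ is the law of the ranked pieces in stick breaking with independent $\mathrm{Beta}(1,\theta)$ factors. Borodin, Diaconis and Fulman \cite{BDF} asked what becomes of the cycle structure under non uniform laws such as the Mallows models. For short cycles Mukherjee \cite{M} gave a general answer: convergence to a permuton with a positive continuous density, together with an equi-continuity condition, implies Poisson limits. This paper proves a general result of this kind for long cycles.

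Long cycles are expected to follow a Poisson--Dirichlet law in great generality \cite{GUW,GLU}. The basic example is the interchange process, in which transpositions occur at Poisson times on the edges of a graph. Weighting it by $\theta^{\cyc(\pi)}$, where $\cyc(\pi)$ is the number of cycles, should give $PD(\theta)$. The case $\theta=2$ is T\'oth's representation \cite{Toth} of the quantum Heisenberg ferromagnet.

Schramm \cite{Schramm} proved the conjecture for the complete graph with $\theta=1$. The limit is also known for an annealed model of spatial permutations \cite{BetzU}, and for the Mallows model with Kendall's Tau when $n(1-q)^2\to0$ \cite{GP}. For the interchange process on other graphs, even the existence of macroscopic cycles is difficult. It was proved for Hamming graphs in \cite{AKM}, for random regular graphs by Poudevigne-Auboiron \cite{Pou}, and for a wider class of sparse random graphs by Klippel \cite{Klippel}. Infinite cycles on trees are studied in \cite{Angel,Hammond}. On $\Z^d$ with $d\ge5$, $\theta=1$ and large time, infinite cycles were constructed by Elboim and Sly \cite{ES}, who have also announced the Poisson--Dirichlet law on the corresponding tori. Benassi and Ueltschi \cite{BU} formulate the conjecture through correlations between distant points, and verify part of it for a loop model related to the XY model.

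In the examples of \cite{M}, equi-continuity is checked by comparing the probability of $\pi$ with that of $\pi$ composed with transpositions of nearby points. We keep only this comparison, and we allow the ratio of the probabilities to be of order one. Throughout, $G_n$ is a graph on $[n]$ with degrees at most a constant $D$, and $n$ tends to infinity along some set of integers. We write $t_{ab}$, or $t_e$ if $e=\{a,b\}$, for the transposition of $a$ and $b$. Thus $\pi t_{ab}$ sends $a$ to $\pi(b)$. The random permutation $\pi_n=\pi_\omega$ is defined on a probability space $(\Omega_n,\P_n)$.

\begin{defn}\label{def:regular}
Let $\theta>0$. The sequence $\{\pi_n\}$ is \emph{$\theta$-regular} on $\{G_n\}$ if for every edge $e$ of $G_n$ there are a rate $c_\omega(e)\in[0,1]$ and a Markov kernel $Q_e$ on $\Omega_n$ with the following properties.
\begin{enumerate}
\item[(R1)] For $Q_e(\omega,\cdot)$-almost every $\omega'$ we have $\pi_{\omega'}=\pi_\omega t_e$, and $c_{\omega'}(f)=c_\omega(f)$ for all edges $f$ disjoint from $e$.
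\item[(R2)] The measures
\[
M_e(d\omega,d\omega'):=\theta^{(\cyc(\pi_{\omega'})-\cyc(\pi_\omega))/2}\,c_\omega(e)\,\P_n(d\omega)\,Q_e(\omega,d\omega')
\]
satisfy $\sum_e\|M_e-M_e^*\|_{TV}=o(n)$, where $M_e^*$ is $M_e$ with $\omega$ and $\omega'$ exchanged.
\item[(R3)] $\lim_{\veps\to0}\limsup_{n\to\infty}\frac1n\sum_e\P_n(c_\omega(e)<\veps)=0$.
\end{enumerate}
\end{defn}

For example, if $\P_n(\pi)\propto\theta^{\cyc(\pi)}W(\pi)$ with $W(\pi)=\prod_xA(x,\pi(x))$, then (R1) and (R2) hold with the Metropolis rates $\min\{1,W(\pi t_e)/W(\pi)\}$.

Let $P$ be the transition matrix of the walk on $G_n$ which moves to each neighbour with probability $1/(2D)$, and otherwise stays where it is. It is symmetric and positive semidefinite. Let $o$ be a uniform vertex, and given $o$ let $y_1,y_2,\dots$ be i.i.d.\ with law $P^R(o,\cdot)$. These points are independent of $\pi_n$.

\begin{defn}\label{def:thin}
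The sequence $\{\pi_n\}$ is \emph{thin} if
\[
\lim_{R\to\infty}\lim_{\ell\to\infty}\limsup_{n\to\infty}\P\big(y_1=\pi_n^s(o)\text{ for some }|s|\le\ell\big)=0.
\]
\end{defn}

Since $n\to\infty$ first, this condition concerns only the local limit of the model. It says that no single cycle of the local limit fills a positive proportion of space.

A permutation $\pi$ \emph{induces} a permutation $\sigma$ on distinct points $(x_i)_{i\in A}$: we set $\sigma(i)=j$ if $x_j$ is the first of these points in the sequence $\pi(x_i),\pi^2(x_i),\dots$. The Ewens law on permutations of a set of size $k$ is
\[
\Ew_\theta(\sigma):=\frac{\theta^{\cyc(\sigma)}}{\theta(\theta+1)\cdots(\theta+k-1)}.
\]
It is the law induced on $k$ uniform points by circles whose lengths have law $PD(\theta)$. By Kingman's theorem this property characterizes $PD(\theta)$; see \cite[Chapters 2 and 3]{Pitman}. Our first theorem shows that long cycles always induce this law on distant points.

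\begin{thm}\label{thm:local}
Suppose $\{\pi_n\}$ is $\theta$-regular and thin. For $A\subset[k]$ and a permutation $\sigma$ of $A$, let $q_{n,\ell,R}(k,A,\sigma)$ be the probability that $y_1,\dots,y_k$ are distinct, that $y_i$ lies in a cycle longer than $\ell$ exactly when $i\in A$, and that $\pi_n$ induces $\sigma$ on $(y_i)_{i\in A}$. Pass to any subsequence along which all these probabilities converge. Then there is a random variable $\mathsf m\in[0,1]$ such that for all $k,A,\sigma$,
\[
\lim_{R\to\infty}\lim_{\ell\to\infty}\lim_{n\to\infty}q_{n,\ell,R}(k,A,\sigma)=\E\big[\mathsf m^{|A|}(1-\mathsf m)^{k-|A|}\big]\,\Ew_\theta(\sigma).
\]
\end{thm}

To pass from correlations to cycle lengths we have to exclude bottlenecks. Let $\partial S$ be the set of edges of $G_n$ with exactly one endpoint in $S$.

\begin{defn}\label{def:expanding}
The sequence $\{\pi_n\}$ is \emph{expanding} if for every $\veps>0$ there is $\delta>0$ such that, with probability tending to one,
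\[
|\partial S|+|\pi_n(S)\setminus S|\ge\delta n\quad\text{for all }S\subset[n]\text{ with }\veps n\le|S|\le(1-\veps)n.
\]
The graphs $G_n$ are \emph{expanders} if the second largest eigenvalue of $P$ is at most a constant $\zeta<1$.
\end{defn}

Write $C(x)$ for the cycle through $x$, and $m_n$ for the fraction of points in cycles longer than $\sqrt n$.

\begin{thm}\label{thm:global}
Suppose $\{\pi_n\}$ is $\theta$-regular, thin and expanding. The last two conditions hold automatically if the graphs $G_n$ are expanders. Then the following hold.
\begin{enumerate}
\item[(a)] Cycles of intermediate length carry no mass:
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}\P\big(\ell<|C(o)|<n/\ell\big)=0.
\]
\item[(b)] Along any subsequence on which $m_n\stackrel{d}{\to}m$, we have
\[
(m_n,\mathbf L_n)\stackrel{d}{\to}(m,m\boldsymbol\xi),
\]
where $\boldsymbol\xi$ has law $PD(\theta)$ and is independent of $m$.
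\end{enumerate}
\end{thm}

\begin{remark}
A transposition splits one cycle or merges two, and $PD(\theta)$ is reversible for the split-merge chain driven by two independent uniform points. This explains the conjecture \cite{Schramm,GUW,GLU}; see also \cite{IT}. The difficulty is to show that two \emph{neighbours} sit on the long cycles as independent uniform points would.

We do this without exploring the cycles. By the ergodic theorem, the frequency with which a trajectory passes next to a given cycle is the same in its past and in its future. One transposition joins the past of one trajectory to the future of another, and this forces their frequencies to agree. The comparison of past and future averages is Hopf's idea \cite{Hopf}. Local surgery is used as in Burton and Keane \cite{BK}, and frequencies which survive surgery as in Lyons and Schramm \cite{LS}. The new obstacle is that the surgery changes the very cycles whose frequencies are being measured. It is dealt with in Lemmas \ref{lem:constant} and \ref{lem:position}.
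\end{remark}

\subsection{Applications}

We apply the two theorems to three families of random permutations.

\begin{enumerate}
\item[(i)] The first is the interchange process. Place marks on $E(G_n)\times[0,\beta]$ according to a Poisson process of rate one, and let $\pi_n$ be the result of applying the corresponding transpositions in order of time. The \emph{interchange process with weight $\theta$} is obtained by tilting the law of the marks by $\theta^{\cyc(\pi_n)}$.

\begin{cor}\label{cor:interchange}
Let $\pi_n$ be the interchange process on $G_n$ with weight $\theta>0$ at time $\beta_n$, where $\inf_n\beta_n>0$. Then $\{\pi_n\}$ is $\theta$-regular. If the graphs $G_n$ are expanders, the following also hold.
\begin{enumerate}
\item[(a)] The conclusions of Theorem \ref{thm:global} are valid.
\item[(b)] For $\beta_n=\beta$ we have $\lim_{\beta\to\infty}\liminf_{n\to\infty}\E m_n=1$.
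\item[(c)] Suppose that $\theta=1$, that $\beta_n=\beta$, and that $G_n$ converges locally to a random rooted graph $(G,o)$. Let $m(\beta)$ be the probability that $o$ lies in an infinite cycle of the interchange process on $G$ at time $\beta$. Then $\mathbf L_n\stackrel{d}{\to}m(\beta)\boldsymbol\xi$, where $\boldsymbol\xi$ has law $PD(1)$.
\end{enumerate}
\end{cor}

Part (b) gives macroscopic cycles on every bounded degree expander, for every $\theta$. By part (c), a random $d$-regular graph with $d\ge3$ has macroscopic cycles at exactly those times at which the $d$-regular tree has infinite cycles.

On the tori $(\Z/L\Z)^d$, thinness holds along a locally convergent subsequence if, in the infinite volume limit, the probability that $0$ and $x$ share a cycle tends to zero as $|x|\to\infty$. Under this assumption Theorem \ref{thm:local} gives the correlation form of the Poisson--Dirichlet conjecture for all $d$, $\beta$ and $\theta$.

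\item[(ii)] The second is the exponential family with Spearman's statistic considered in \cite{M}, with the graph distance $d$ of a connected graph $G_n$ in place of $|i-j|/n$:
\begin{align}\label{eq:spearman}
\P_n(\pi)\propto\theta^{\cyc(\pi)}\exp\Big\{-\beta_n\sum_{x\in[n]}d(x,\pi(x))^2\Big\}.
\end{align}

\begin{cor}\label{cor:spearman}
Let $\pi_n$ have law \eqref{eq:spearman}, where $\beta_n>0$ and $\sup_n\beta_n<\infty$. Then $\{\pi_n\}$ is $\theta$-regular. If the graphs $G_n$ are expanders, the conclusions of Theorem \ref{thm:global} are valid. If they are also vertex transitive, then for $\beta_n=\beta$ we have $\lim_{\beta\to0}\liminf_{n\to\infty}\E m_n=1$.
\end{cor}

\item[(iii)] The third is the class of $\mu$ random permutations \cite{HKMRS}. Let $\mu$ be a probability measure on $[0,1]^2$ with uniform marginals. Sample $n$ independent points from $\mu$, and let $\pi_n(i)$ be the vertical rank of the point with horizontal rank $i$. Here $G_n$ is a path, and the expansion comes from the permutation itself.

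\begin{cor}\label{cor:mu}
Suppose $\mu$ has a density, and $\mu(A\times A^c)>0$ for every Borel set $A$ of Lebesgue measure strictly between $0$ and $1$. Then $\mathbf L_n\stackrel{d}{\to}PD(1)$.
\end{cor}

The density need not be continuous, bounded or positive.
\end{enumerate}

Regularity alone is not sufficient, as the next proposition shows. Part (a) violates the conclusion of Theorem \ref{thm:local}, and part (b) violates that of Theorem \ref{thm:global}.

\begin{ppn}\label{ppn}
Let $G_n$ be the path on $[n]$.
\begin{enumerate}
\item[(a)] There is a $1$-regular sequence in which one cycle contains a positive fraction of the points, and the remaining points lie in cycles of tight length.
\item[(b)] There is a $1$-regular thin sequence with $|C(o)|\to\infty$ and $L_1\to0$ in probability.
\end{enumerate}
\end{ppn}

\subsection{Scope of future research}
We do not prove thinness on tori. It would be interesting to exclude an infinite cycle of positive density on $\Z^d$ at all temperatures. Tori are not expanders, so passing from Theorem \ref{thm:local} to cycle lengths there would need a quantitative form of our argument. The hypercube, whose degrees are unbounded, raises a similar question. Finally, the method may extend to loop models with reversals, where the expected limit is $PD(\theta/2)$.

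\subsection{Outline of the paper}
Theorems \ref{thm:local} and \ref{thm:global} are proved in Section \ref{sec:two}. The three corollaries and Proposition \ref{ppn} are proved in Section \ref{sec:three}.

\section{Proofs of main results}\label{sec:two}

In this section $\{\pi_n\}$ is $\theta$-regular and thin, and $\Theta:=\max(\theta,1/\theta)$.

\subsection{The limit space}

We need a limit which remembers both the local picture and the way in which nearby points are connected far away. Fix a non principal ultrafilter $\cU$, and take all limits in $n$ along $\cU$. Give $\Omega_n\times[n]$ the product of $\P_n$ and the uniform law. The ultraproduct of these spaces carries the Loeb probability measure $\bP$, with expectation $\bE$. A set or map is \emph{internal} if it is the ultraproduct of measurable sets or maps. We use the following standard facts \cite{Loeb,Cutland,ElekSz}.
\begin{itemize}
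\item Internal sets, and limits of uniformly bounded measurable functions, are measurable. Their measures and integrals are the corresponding limits.
\item A set is null if and only if it is contained in internal sets of arbitrarily small measure.
\item A measurable map into a countable set agrees almost everywhere with an internal map.
\end{itemize}
In particular, a sequence of measure preserving bijections induces a measure preserving bijection.

A point of the limit space is a pair $(\omega,o)$. The \emph{root} $o$ lies in the ultraproduct $\mathbf V$ of the sets $[n]$, which carries a graph $G$ with degrees at most $D$. The configuration $\omega$ determines a permutation $\pi$ of $\mathbf V$ and limiting rates $c(e)\in[0,1]$.

\begin{defn}
A \emph{cycle} is an ultraproduct of cycles of the permutations $\pi_n$. We list a cycle $C$ in the order of $\pi$, starting from its smallest vertex $\min C$. This defines a linear order $\prec$ on $C$, and sets $C_{\preceq b}$ and $C_{\succ b}$ for $b\in C$.

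The \emph{orbit} of $x$ is $\{\pi^sx:s\in\Z\}$. An infinite orbit is a \emph{line}, and $\Lambda$ is the union of all lines. A cycle is either a finite orbit or a union of lines, and in the second case it is \emph{long}.

A \emph{block} is a connected component of $G$. The \emph{cluster} $X$ is the smallest union of blocks which contains $o$ and is invariant under $\pi^{\pm1}$. It is countable. We write $\cO$, $\cB$ and $\cI$ for the $\sigma$-fields of events which are unchanged when the root is moved within its orbit, its block and its cluster respectively.
\end{defn}

The edges of $G_n$ can be divided into $D+1$ matchings. So the root can be moved to any point of $X$ by one of countably many words in $\pi^{\pm1}$ and $D+1$ involutions, all of which preserve $\bP$. Hence an almost sure property of the root holds almost surely at every point of $X$. For the same reason we have the mass transport identity
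\begin{align}\label{eq:mtp}
\bE\sum_{y\in X}F(\omega,o,y)=\bE\sum_{y\in X}F(\omega,y,o),\qquad F\ge0.
\end{align}
The walk $P$ acts on $L^2(\bP)$ by moving the root. It is a positive semidefinite contraction, so $P^R\to\bE[\,\cdot\,|\cB]$ strongly as $R\to\infty$.

By (R3), almost surely $c(e)>0$ for all edges in $X$. At most a fraction $1/\ell$ of the vertices are the smallest vertex of a cycle longer than $\ell$. So almost surely no line in $X$ contains the smallest vertex of its cycle, and every line in $X$ is an interval for $\prec$. Thinness says that
\begin{align}\label{eq:thin}
\lim_{R\to\infty}\bE\,P^R(o,\text{orbit of }o)=0.
\end{align}
In particular blocks are almost surely infinite.

The first lemma allows us to apply almost sure statements to locally modified configurations.

\begin{lem}\label{lem:surgery}
Every set of full measure contains a set $\mathbf T$ of full measure, invariant under moving the root in its cluster, with the following property. If $(\omega,o)\in\mathbf T$ and $a\ne b$ lie in a common block of $X$, then there is $\omega'$ such that $(\omega',o)\in\mathbf T$, $\pi'=\pi t_{ab}$, and $c'=c$ outside a finite set of edges.
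\end{lem}

\begin{proof}
Let $N$ be null. Let $N'$ be the set of $(\omega,o)$ for which there is an edge $e\ni o$ such that every $\omega'$ satisfying the conclusions of (R1) has $(\omega',o)\in N$. Cover $N$ by the ultraproduct of sets $A_n$ of probability at most $\veps^2$. Then $N'$ is contained in the internal set on which
\[
\sum_{e\ni o}Q_e\big(\omega,\{\omega':(\omega',o)\in A_n\}\big)\ge1.
\]
Where $c_\omega(e)\ge\veps$ we have $\P_n(d\omega)Q_e(\omega,d\omega')\le\Theta^{1/2}\veps^{-1}M_e$. By (R2) we may replace $M_e$ by $M_e^*$, whose second marginal is at most $\Theta^{1/2}\P_n$. So the expectation of the sum is at most
\[
\frac2n\sum_e\P_n(c_\omega(e)<\veps)+D\Theta\veps+o(1),
\]
and $N'$ is null by (R3).

Now start from the complement of the given set. Alternately close it under root moves and replace $N$ by $N\cup N'$, countably many times. Let $\mathbf T$ be the complement of the union. It has the required property when $a,b$ are adjacent, because $\pi$ and $\pi t_{ab}$ have the same cluster. In general, $t_{ab}$ is a finite product of transpositions of edges in the block.
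\end{proof}

From now on all configurations belong to such a set $\mathbf T$, which we shrink whenever a new almost sure property has been proved. A passage from $\omega$ to $\omega'$ with the properties in Lemma \ref{lem:surgery} is a \emph{flip} if $a$ and $b$ lie on distinct lines. A flip joins the past of $a$ to the future of $b$, and the past of $b$ to the future of $a$. It does not change $\Lambda$. The passage is an \emph{absorption} if $a\in\Lambda$ and $b\notin\Lambda$. An absorption inserts the finite orbit of $b$ into the line of $a$. Primes always refer to $\omega'$.

\begin{lem}\label{lem:finite}
Suppose a measurable rule selects, for each block, finitely many of the lines which meet it, in a way that does not depend on the position of the root in the block. Then almost surely it selects none. In particular, a block which meets $\Lambda$ meets infinitely many lines.
\end{lem}

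\begin{proof}
Let $A$ be the event that the block of $o$ has at most $K$ selected lines and that $o$ lies on one of them. By the Cauchy--Schwarz inequality, $y_1$ and $y_2$ lie on the same orbit with probability at least $\bE(P^R1_A)^2/K\ge\bP(A)^2/K$. The pair $(y_1,y_2)$ is distributed as the two ends of a walk of $2R$ steps. So $\bP(A)=0$ by \eqref{eq:thin}.
\end{proof}

\subsection{Frequencies along lines}

Let $\kappa(x,y)$ be either the rate $c(\{x,y\})$, taken to be zero for non adjacent pairs, or $P^R(x,y)$ for some $R\ge1$. In each case $\kappa$ is symmetric, has bounded range, is positive on edges, and satisfies $\sum_y\kappa(x,y)\le D$. A flip or an absorption changes it at finitely many pairs only.

Call $(x,y)$ a \emph{contact}, and $y$ a \emph{partner} of $x$, if $x$ and $y$ lie on distinct lines and $\kappa(x,y)>0$. For $a\in\Lambda$ and $S\subset\mathbf V$ define the forward and backward frequencies
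\[
\Phi_a^\pm(S):=\lim_{\ell\to\infty}\frac1\ell\sum_{s=1}^\ell\ \sum_{y\in S}\kappa(\pi^{\pm s}a,y)\,1\{(\pi^{\pm s}a,y)\text{ is a contact}\},
\]
whenever the limits exist. They depend on $a$ only through its line. We write $\Phi_a(S)$ when the two are equal.

\begin{lem}\label{lem:freq}
The following hold almost surely for every line in $X$.
\begin{enumerate}
\item[(a)] For a fixed measurable property of $(\omega,x,y)$, the contacts $(x,y)$ with this property have equal forward and backward weighted frequencies along the line. This frequency is positive if the line has at least one such contact.
\item[(b)] $\Phi_a(S)$ exists whenever $S$ is a line or a cycle.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Birkhoff's theorem for the map $(\omega,o)\mapsto(\omega,\pi o)$, together with the fact that $\bE[h|\cO]>0$ almost surely on $\{h>0\}$ when $h\ge0$.

For (b), treat lines and cycles separately. Consider the triples $(\omega,x,S)$ such that $x$ has a partner in $S$. The product of $\bP$ and counting measure is finite on this set. Let $r\ge1$ be the least integer, if there is one, such that $(\omega,\pi^rx,S)$ is again such a triple, and let $T$ send the first triple to the second. The map $T$ is injective and is piecewise a power of $\pi$, so it preserves measure. By Poincar\'e recurrence, almost every $T$-orbit is finite or infinite in both directions. In the first case both frequencies vanish. In the second case the averages of the contact weight and of $r$ converge along the $T$-orbit, and each has the same limit in both directions. The frequency is the ratio of these two limits, and is zero if the second is infinite.
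\end{proof}

\begin{lem}\label{lem:flip}
The following hold almost surely.
\begin{enumerate}
\item[(a)] $\Phi_a(\lambda)=0$ for all $a\in\Lambda\cap X$ and all lines $\lambda$.
\item[(b)] After a flip at $a,b$ we have, for every set $S$,
\begin{align}\label{eq:flip}
\Phi'^{-}_a(S)=\Phi^-_a(S),\qquad\Phi'^{+}_a(S)=\Phi^+_b(S),
\end{align}
where each side exists if the other does. The same holds with $a,b$ exchanged, and frequencies along other lines are unchanged. An absorption changes no frequency.
\item[(c)] If $X$ meets $\Lambda$, then so does every block of $X$. Suppose that a function of lines is unchanged by absorptions, and is almost surely constant on the lines meeting any one block. Then it is constant on $\Lambda\cap X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\lambda$ meet a block $B$, and let $a,b\in B$ lie on two further lines. After a flip at $a,b$, the past of $a$ and the future of $b$ form one line, and $\lambda$ is still a line. Lemma \ref{lem:freq}(b) for $\omega'$ gives $\Phi_a(\lambda)=\Phi_b(\lambda)$. So all the other lines meeting $B$ give $\lambda$ the same frequency $v(\lambda)$.

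The sum of $v$ over any finite set of lines meeting $B$ is at most $D$, because it can be computed along a line outside that set. Thus only finitely many have $v\ge\delta$, for each $\delta>0$, and Lemma \ref{lem:finite} shows that $v=0$. This proves (a), since two lines which have a contact meet a common block.

(b) After a flip, a pair can gain or lose the status of a contact only if both its points lie on the two lines involved. Such pairs have frequency zero by (a), applied to $\omega$ and to $\omega'$. An absorption affects finitely many pairs.

(c) Any two blocks of $X$ are joined by a chain of blocks in which consecutive members $B,\tilde B$ meet a common orbit. Suppose $B$ meets $\Lambda$. If the common orbit is finite, an absorption in $B$ makes it part of a line. In either case a line now meets both blocks. By Lemma \ref{lem:finite}, infinitely many lines meet $\tilde B$, and so $\tilde B$ met $\Lambda$ before the absorption too. The common line shows that the constants belonging to $B$ and $\tilde B$ agree.
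\end{proof}

For $b$ in a long cycle $C$, apply Lemma \ref{lem:freq}(a) to the contacts $(x,y)$ with $x\prec y$, and to those with $y\prec x$. Since lines are intervals, we find that
\begin{align}\label{eq:U}
U(b):=\Phi_b(C_{\succ b})\quad\text{and}\quad \Phi_b(C_{\preceq b})\quad\text{exist}.
\end{align}

\subsection{The weights of the long cycles}

The next lemma is the key step. It says that a line meets its own cycle exactly as often as any other line meets that cycle.

\begin{lem}\label{lem:constant}
Almost surely, if $X$ meets $\Lambda$, there are numbers $\alpha>0$ and $w(C)\ge0$ such that
\[
\Phi_a(\mathbf V)=\alpha,\qquad\Phi_a(C)=w(C)
\]
for all $a\in\Lambda\cap X$ and all cycles $C$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:flip}(c) it is enough to consider the lines which meet one block $B$. Flip at two points $a,b\in B$. Suppose $S$ is $\mathbf V$, or is a finite union of cycles both for $\pi$ and for $\pi'$. Then Lemma \ref{lem:freq} and \eqref{eq:flip} give
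\begin{align}\label{eq:hopf}
\Phi_a(S)=\Phi'^{-}_a(S)=\Phi'^{+}_a(S)=\Phi_b(S).
\end{align}
So $\alpha$ is well defined. A cycle $C$ is an admissible choice of $S$ if it contains both of $a,b$ or neither. Hence $\Phi_a(C)$ takes one value $w_{in}(C)$ for $a\in B\cap C$, and one value $w_{out}(C)$ for $a\in B\cap\Lambda\setminus C$. It remains to show that these agree when $C$ and some other long cycle both meet $B$.

Let $C\ne\tilde C$ be long cycles meeting $B$, and flip at $b\in C$ and $a\in\tilde C$. Taking $S=C\cup\tilde C$ in \eqref{eq:hopf} shows that
\[
\Delta:=w_{in}(C)-w_{out}(C)
\]
is the same for all long cycles meeting $B$.

Suppose in addition that $\min C<\min\tilde C$. The merged cycle is then listed as $C_{\preceq b}$, followed by $\tilde C$ from $\pi a$ round to $a$, followed by $C_{\succ b}$. Its part after $a$ is $C_{\succ b}$, and its part up to $b$ is $C_{\preceq b}$. So \eqref{eq:U} for $\omega'$, together with \eqref{eq:flip}, gives
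\[
\Phi_b^+(C_{\succ b})=\Phi_a^-(C_{\succ b})\le w_{out}(C),\qquad
\Phi_b^-(C_{\preceq b})=\Phi_a^+(C_{\preceq b})\le w_{out}(C).
\]
By \eqref{eq:U} for $\omega$, the left hand sides add up to $w_{in}(C)$. Therefore
\begin{align}\label{eq:delta}
|\Delta|\le w_{out}(C)\quad\text{if }\min C<\min\tilde C\text{ for some long cycle }\tilde C\text{ meeting }B.
\end{align}

Infinitely many lines and at least two long cycles meet $B$. So there is a long cycle $C_0$ meeting $B$ such that infinitely many of these lines lie outside $C_0$. Choose $K$ points of $B$ on distinct lines outside $C_0$, and let $\sigma$ be the permutation induced on them by the cycles. Finitely many flips among these points replace $\pi$ by $\pi\sigma^{-1}$, after which the points lie in $K$ distinct long cycles. These flips do not change $C_0$, $w_{in}(C_0)$ or $w_{out}(C_0)$, and so they do not change $\Delta$. Now \eqref{eq:delta} applies to $K-1$ of the new cycles, and their frequencies along a line of $C_0$ add up to at most $D$. Thus $(K-1)|\Delta|\le D$ for every $K$, and $\Delta=0$.

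To see that $\alpha>0$, choose $a,b\in B$ on distinct lines, at the least possible distance in $G$. The interior vertices of a shortest path between them lie on finite orbits. Absorb these orbits into the line of $a$. This creates a contact without changing $\alpha$, so $\alpha>0$ by Lemma \ref{lem:freq}(a).
\end{proof}

Set $m:=\bP(o\in\Lambda|\cI)$ and $m_B:=\bP(o\in\Lambda|\cB)$, where $B$ is the block of the root. By Lemma \ref{lem:flip}(c), both are almost surely positive exactly when $X$ meets $\Lambda$. We now identify the frequencies along lines with densities in space.

\begin{lem}\label{lem:weights}
On $\{m>0\}$ the long cycles meeting $X$ can be enumerated as a finite or infinite list $C_1,C_2,\dots$, measurably and independently of the position of the root in $X$. The numbers $p_j=p(C_j):=\bP(o\in C_j|\cI)/m$ are positive and nonincreasing, and add up to one. For every choice of $\kappa$,
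\begin{align}\label{eq:weights}
w(C_j)=\alpha p_j,\qquad\text{and}\qquad\bP(o\in C_j|\cB)=m_Bp_j.
\end{align}
\end{lem}

\begin{proof}
Write $w_R$ for $w$ when $\kappa=P^R$, and set $\bar w:=\sum_{R\ge1}2^{-R}w_R$. If two distinct lines of a cycle $C$ meet one block, they have a contact for large $R$. Then $\bar w(C)>0$ by Lemma \ref{lem:freq}(a), applied to contacts within a cycle. If two distinct long cycles with $\bar w=0$ met one block, a flip would merge them into a cycle of this kind with $\bar w=0$, which is impossible. So each block meets at most one line whose cycle has $\bar w=0$, and by Lemma \ref{lem:finite} it meets none. Since $\sum_C\bar w(C)\le1$, we can enumerate the long cycles meeting $X$ by decreasing $\bar w$, breaking ties by their smallest vertices.

Define an operator on $L^2(\bP)$ by
\[
\mathcal Kf(\omega,o):=\sum_{y}\kappa(o,y)\,1\{(o,y)\text{ is a contact}\}\,f(\omega,y).
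\]
It is self adjoint by \eqref{eq:mtp}, and it commutes with multiplication by bounded $\cI$-measurable functions. The functions $f_j:=1\{o\in C_j\}$ and $1_\Lambda:=1\{o\in\Lambda\}$ are $\cO$-measurable. Lemma \ref{lem:constant} says that
\[
\bE[\mathcal Kf_j|\cO]=w(C_j)1_\Lambda,\qquad\bE[\mathcal K1_\Lambda|\cO]=\alpha1_\Lambda.
\]
Hence
\[
\alpha mp_j=\bE[f_j\,\mathcal K1_\Lambda|\cI]=\bE[1_\Lambda\,\mathcal Kf_j|\cI]=m\,w(C_j).
\]
This is the first identity in \eqref{eq:weights}. It also shows that $p_j$ is proportional to $\bar w(C_j)$.

Now let $h:=f_j-p_j1_\Lambda$ and $\kappa=P^R$. Then $\bE[\mathcal Kh|\cO]=0$, and so $\langle h,\mathcal Kh\rangle=0$. The difference between $\langle h,P^Rh\rangle$ and $\langle h,\mathcal Kh\rangle$ comes from pairs on the same line, and it tends to zero by \eqref{eq:thin}. Therefore $\|\bE[h|\cB]\|_2^2=\lim_R\langle h,P^Rh\rangle=0$.
\end{proof}

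Since $P^R\to\bE[\,\cdot\,|\cB]$ strongly, there is a deterministic sequence $R_i\to\infty$ such that almost surely, for every block $B\subset X$, every $x\in B$ and every long cycle $C$ meeting $X$,
\begin{align}\label{eq:density}
P^{R_i}(x,\Lambda)\to m_B,\qquad P^{R_i}(x,C)\to m_B\,p(C).
\end{align}
Blocks are infinite, so $P^R(x,F)\to0$ for finite sets $F$. It follows that flips and absorptions do not change $m_B$.

\subsection{Positions within the cycles}

From now on $\kappa=c$. Set $u(x):=U(x)/\alpha$, and define the \emph{position} of a point $x\in C_j\cap X$ by
\[
Z(x):=(j,u(x))\in\{j\}\times[0,p_j].
\]
Let $\nu$ be Lebesgue measure on $\bigcup_j\{j\}\times[0,p_j]$. It is an $\cI$-measurable probability measure.

\begin{lem}\label{lem:position}
The following hold almost surely on $\{m>0\}$.
\begin{enumerate}
\item[(a)] Let $a\prec b$ lie in one block and on distinct lines of a cycle $C$. A flip at $a,b$ splits off the long cycle $I=\{x\in C:a\prec x\preceq b\}$, and $p'(I)=u(a)-u(b)$.
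\item[(b)] Given $\cB$ and $o\in\Lambda$, the position $Z(o)$ has law $\nu$.
\item[(c)] The function $u$ is nonincreasing along $C\cap X$, for every long cycle $C$.
\item[(d)] For every bounded measurable $F$,
\[
\bE\Big[\sum_{y:\,(o,y)\text{ is a contact}}c(\{o,y\})\,F(Z(o),Z(y))\,\Big|\,\cI\Big]=m\alpha\int F\,d\nu^{\otimes2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The flip changes neither $\alpha$ nor $m_B$. Apply Lemma \ref{lem:constant}, \eqref{eq:weights} and \eqref{eq:density} to the cycle $I$ of $\pi'$, and return to $\omega$ by Lemma \ref{lem:flip}(b). This gives
\begin{align}\label{eq:arc}
\Phi_x(I)=\alpha p'(I)\ \text{ for all }x\in\Lambda\cap X,\qquad P^{R_i}(a,I)\to m_B\,p'(I),
\end{align}
where $B$ is the block of $a$. After the flip, the part of the cycle of $a$ which follows $a$ is $C_{\succ b}$. So \eqref{eq:U} for $\omega'$ gives $\Phi_a^-(C_{\succ b})=\Phi_b^+(C_{\succ b})=U(b)$. Hence $U(a)-U(b)=\Phi_a^-(I)=\alpha p'(I)$.

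(b) Let $B$ be the block of the root, and let $\nu_B$ be the conditional law in question. Since $p'(I)>0$ in (a), the function $u$ is strictly decreasing along the lines of a cycle which meet $B$. So $Z$ is injective on the lines meeting $B$. The rule which selects the lines whose position has $\nu_B$-mass at least $\delta$ therefore selects finitely many. By Lemma \ref{lem:finite}, $\nu_B$ has no atoms.

Pass to a subsequence of $R_i$ along which, almost surely, the image under $Z$ of $P^{R_i}(o,\cdot)$ restricted to $\Lambda$ converges weakly to $m_B\nu_B$. Then (a) and \eqref{eq:arc} show that
\[
\nu_B\big(\{j\}\times[u(b),u(a)]\big)=u(a)-u(b)\quad\text{for all }a\prec b\text{ in }C_j\cap B.
\]
Let $H(s):=\nu_B(\{j\}\times[0,s])$. This function is continuous, and $H(p_j)=p_j$ by \eqref{eq:weights}. We have shown that $H(s)-s$ is constant on the closure of $u(C_j\cap B)$, and by the weak convergence this closure contains the support of $dH$. Since $H$ maps that support onto $[0,p_j]$, the support is a translate of $[0,p_j]$ contained in $[0,p_j]$. So $H(s)=s$, which proves (b). We have also shown that
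\begin{align}\label{eq:dense}
u(C_j\cap B)\text{ is dense in }[0,p_j],\text{ for every block }B\subset X.
\end{align}

(c) Let $x\prec a$ in $C\cap X$, with $u(a)>0$. By \eqref{eq:dense} there are points $b\in C$ in the block of $a$ with $u(b)<u(a)$ and $u(b)$ arbitrarily small. These satisfy $a\prec b$, so $C_{\succ x}$ contains the arc $I$ of part (a). By \eqref{eq:arc}, $u(x)\ge u(a)-u(b)$. Hence $u(x)\ge u(a)$.

(d) By Birkhoff's theorem, the weighted empirical distribution of the positions of the partners along the line of $o$ converges weakly to $\alpha\nu_o$, for some probability measure $\nu_o$. For $a\prec b$ in $C_j$ as in (a), part (c) shows that all points of $I\cap X$ have positions in the closed set $\{j\}\times[u(b),u(a)]$. By \eqref{eq:arc}, this set has $\nu_o$-mass at least $u(a)-u(b)$. By \eqref{eq:dense} it follows that $\nu_o\ge\nu$, and so $\nu_o=\nu$. Thus
\[
\bE[\mathcal K(\phi(Z)1_\Lambda)|\cO]=\alpha\,\nu(\phi)\,1_\Lambda
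\]
for bounded continuous $\phi$. Since $Z(o)$ is $\cO$-measurable, part (b) now gives (d) for products $F=\psi\otimes\phi$. The general case follows by a monotone class argument.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:local} and \ref{thm:global}}

Regard each set $\{j\}\times[0,p_j]$ as a circle, oriented by decreasing $u$. By Lemma \ref{lem:position}(c), if points of $\Lambda\cap X$ have distinct positions, then the cycles induce the same permutation on them as the circles induce on their positions. For $\sigma\in S_k$ let $E_\sigma(p)$ be the probability that the circles induce $\sigma$ on $k$ independent points with law $\nu$.

\begin{lem}\label{lem:ewens}
Let $g\ge0$ be bounded, $\cI$-measurable and unchanged by flips. Then
\[
\bE[m\,g\,E_\sigma(p)]=\bE[m\,g]\,\Ew_\theta(\sigma)\quad\text{for all }k\text{ and }\sigma\in S_k.
\]
\end{lem}

\begin{proof}
We may assume $k\ge2$. Let $\mathbf M$ be the Loeb measure on quadruples $(\omega,\omega',a,b)$ obtained by giving each oriented edge $(a,b)$ the measure $M_{\{a,b\}}/n$. By (R2) it is symmetric in $\omega$ and $\omega'$. Its marginal on $(\omega,a,b)$ has density $\theta^{\pm1/2}c(\{a,b\})$ with respect to $\bP(d\omega,da)$ and counting measure on the neighbours $b$ of $a$. The sign is $+$ exactly when $a,b$ share a cycle. Restrict $\mathbf M$ to the event that $a,b$ lie on distinct lines, which is the same event for $\omega$ and for $\omega'$. By (R1), the passage from $\omega$ to $\omega'$ is then almost everywhere a flip.

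Let $F_\sigma(\omega,a,b)$ be the probability that the circles induce $\sigma$ on $Z(a),Z(b),z_3,\dots,z_k$, where the $z_i$ are independent with law $\nu$. Cutting the circles at $Z(a)$ and $Z(b)$ produces an arc starting at $Z(a)$, an arc starting at $Z(b)$, and the untouched circles. If $a,b$ share a cycle, Lemmas \ref{lem:position}(a) and \ref{lem:flip}(b) show that the flip exchanges the lengths of these two arcs and preserves the lengths of the untouched circles. If they do not, the same holds by exchanging the roles of $\omega$ and $\omega'$. Therefore, with $t=t_{12}$,
\[
F_\sigma(\omega,a,b)=F_{\sigma t}(\omega',a,b).
\]
Since $g/\alpha$ is unchanged by flips, the symmetry of $\mathbf M$ gives
\[
\int\frac g\alpha\,F_\sigma(\omega,a,b)\,d\mathbf M=\int\frac g\alpha\,F_{\sigma t}(\omega,a,b)\,d\mathbf M.
\]
Let $s:=\cyc(\sigma t)-\cyc(\sigma)$, which is $+1$ if $1,2$ share a cycle of $\sigma$ and $-1$ otherwise. By Lemma \ref{lem:position}(d), the last identity reads
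\[
\theta^{s/2}\,\bE[m\,g\,E_\sigma(p)]=\theta^{-s/2}\,\bE[m\,g\,E_{\sigma t}(p)].
\]
So the function $\sigma\mapsto\theta^{-\cyc(\sigma)}\bE[m\,g\,E_\sigma(p)]$ is invariant under right multiplication by $t_{12}$. It is also invariant under conjugation. Hence it is invariant under right multiplication by every transposition, and is constant.
\end{proof}

We need a supply of such functions $g$. For a bounded Borel function $\phi\ge0$, let $g_\phi$ be the average of $\phi(m_{B(x)})$ as $x$ runs along a line, where $B(x)$ is the block of $x$. The forward and backward averages agree, and the numbers $m_{B(x)}$ are unchanged by flips and absorptions. As in \eqref{eq:hopf}, and by Lemma \ref{lem:flip}(c), $g_\phi$ has one value on $\Lambda\cap X$, and this value is unchanged by flips. Moreover
\begin{align}\label{eq:gphi}
m\,g_\phi=\bE[1_\Lambda\,\phi(m_B)|\cI]=\bE[m_B\,\phi(m_B)|\cI].
\end{align}
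Take $\phi(x)=\min(1/x,K)$ and let $K\to\infty$. Then $g_\phi\to1/m$ on $\{m>0\}$, so $m$ itself is unchanged by flips.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose $\cU$ to contain the given subsequence. Then $\lim_\ell\lim_nq_{n,\ell,R}(k,A,\sigma)$ is the probability, in the limit space, that the $y_i$ are distinct, that $\{i:y_i\in\Lambda\}=A$, and that the cycles induce $\sigma$ on $(y_i)_{i\in A}$. As $R\to\infty$ the $y_i$ are distinct with probability tending to one, by \eqref{eq:thin}. By Lemma \ref{lem:position}(b), the image under $Z$ of $P^R(o,\cdot)$ restricted to $\Lambda$ converges weakly in probability to $m_B\nu$. As $\nu$ has no atoms, the triple limit equals
\[
\bE\big[m_B^{|A|}(1-m_B)^{k-|A|}E_\sigma(p)\big].
\]
If $|A|\le1$ then $E_\sigma(p)=\Ew_\theta(\sigma)=1$. Otherwise let $\phi(x):=x^{|A|-1}(1-x)^{k-|A|}$. By \eqref{eq:gphi} and Lemma \ref{lem:ewens}, the expression equals
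\[
\bE[m\,g_\phi\,E_\sigma(p)]=\bE[m_B\,\phi(m_B)]\,\Ew_\theta(\sigma).
\]
This proves the theorem with $\mathsf m=m_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose first that the sequence is thin and expanding. Let $\psi_n$ be measurable functions on $\Omega_n\times[n]$, each with finitely many values, whose ultraproduct $\psi$ is almost surely constant on the cluster. We claim that $\psi$ agrees almost surely with an internal function of $\omega$ alone.

Indeed, the expected number of edges of $G_n$ and of pairs $(x,\pi_n(x))$ across which $\psi_n$ changes is $o(n)$. If $\veps<1/3$ and no level set of $\psi_n(\omega,\cdot)$ has more than $(1-\veps)n$ points, then some union of level sets has size between $\veps n$ and $(1-\veps)n$. By Definition \ref{def:expanding}, this has probability tending to zero. So $\psi$ agrees almost surely with the most frequent value of $\psi_n(\omega,\cdot)$, which proves the claim.

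In particular, every event in $\cI$ agrees almost surely with an internal event depending only on $\omega$. It follows that for every internal family of sets $S(\omega)\subset\mathbf V$,
\begin{align}\label{eq:global}
\bP(o\in S|\cI)=\lim_n|S_n|/n.
\end{align}

Next fix $j$. Among the countably many words which move the root, take the first which moves it into $C_j$, using a dummy value if there is no $C_j$. This is a measurable map into a countable set, so it agrees almost surely with an internal map. Hence $\min C_j$ agrees almost surely with an internal function, and it is constant on the cluster. By the claim, $C_j$ is almost surely an internal cycle depending only on $\omega$. By \eqref{eq:global}, its length divided by $n$ has limit $mp_j>0$.

Thus almost surely on $\{o\in\Lambda\}$, the cycle of the root has length of order $n$. If (a) failed, there would be a subsequence and $\ell_n\to\infty$ along which $\P(\ell_n<|C(o)|<n/\ell_n)$ stays bounded away from zero. Choosing $\cU$ to contain this subsequence gives a contradiction. This proves (a).

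For (b), choose $\cU$ to contain the given subsequence. The events $\{o\in\Lambda\}$ and $\{|C(o)|>\sqrt n\}$ agree almost surely, so $m=\lim_nm_n$ by \eqref{eq:global}. The relative lengths $mp_j$ of the cycles $C_j$ add up to $m$, so no other cycle has length of order $n$. Hence $\lim_n\mathbf L_n=(mp_1,mp_2,\dots)$. Apply Lemma \ref{lem:ewens} with $g$ an arbitrary bounded nonnegative function of $m$. By Kingman's characterization, on $\{m>0\}$ the conditional law of $p$ given $m$ is $PD(\theta)$. This proves (b).

Finally, suppose that the graphs $G_n$ are expanders. Since
\[
\frac{|\partial S|}{2D}=\langle1_S,(I-P)1_S\rangle\ge(1-\zeta)|S|\Big(1-\frac{|S|}n\Big),
\]
every sequence of permutations is expanding. For later use we prove thinness on a disjoint union of any number of copies of $G_n$. If a set $S$ meets the copies in sets $S^i$, then
\begin{align}\label{eq:spectral}
\langle1_S,P^R1_S\rangle\le\zeta^R|S|+\sum_i|S^i|^2/n.
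\end{align}
Let $K:=\lceil\sqrt n\rceil$. Cut each cycle longer than $K$ into arcs of length $K$ and at most one shorter arc, and leave the other cycles whole. The fraction of points within $\ell$ steps of a cut is $O(\ell/K)$. Summing \eqref{eq:spectral} over the pieces shows that $o$ and $y_1$ lie in the same piece with probability at most $\zeta^R+K/n$. So the probability in Definition \ref{def:thin} is at most $\zeta^R+o(1)$.
\end{proof}

\section{Proofs of Corollaries \ref{cor:interchange}--\ref{cor:mu} and Proposition \ref{ppn}}\label{sec:three}

We record a consequence of Theorem \ref{thm:global}(b). Two points share a cycle with probability $1/(1+\theta)$ under the Ewens law, and so
\begin{align}\label{eq:square}
\E\sum_jL_j^2-\frac{\E m_n^2}{1+\theta}\to0.
\end{align}

\begin{proof}[Proof of Corollary \ref{cor:interchange}]
We prove regularity in a form which will also give part (b). Divide $[0,\beta_n]$ into $J=J_n$ intervals of length $h=\beta_n/J$, where $h\ge h_0$ for a constant $h_0\in(0,1]$. Let $\tau_j$ be the permutation produced by the marks in $[jh,(j+1)h)$, and define
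\[
\hat\pi_n(x,j):=(\tau_j(x),j+1),\qquad(x,j)\in[n]\times\Z/J\Z.
\]
The underlying graph is the disjoint union of $J$ copies of $G_n$. The cycles of $\hat\pi_n$ correspond to those of $\pi_n$, and a cycle of $\pi_n$ of length $r$ becomes a cycle with $r$ points in each copy. For $J=1$ we recover $\pi_n$.

Consider the edge $e$ in copy $j$. Let $s$ be the time from $jh$ to the next mark on an edge which meets $e$, including $e$ itself, truncated at $h_0$. We allow two moves. At rate $s/2$ we add a mark on $e$ at a uniform time in $(jh,jh+s)$. If $s<h_0$ and the next mark is on $e$, then at rate $1/2$ we delete it. Let $c$ be the total rate, and let $Q$ be the law of the outcome.

Each move replaces $\tau_j$ by $\tau_jt_e$ and leaves the rates of disjoint edges unchanged, which is (R1). The two moves are inverse to each other, and by Mecke's formula they are reversible for the Poisson process. After the tilt, this says that $M_e=M_e^*$. Mecke's formula also shows that the tilted process has intensity at most $\Theta$, because one mark changes $\cyc$ by one. Hence $\P_n(s<\veps)\le2D\Theta\veps$ for $\veps<h_0$, which gives (R3). So $\{\hat\pi_n\}$ is $\theta$-regular. Taking $J=1$ proves the first assertion and part (a).

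(b) Suppose the claim fails. By \eqref{eq:square} there are $\veps>0$, a subsequence, and times $\beta_n\to\infty$ along which $\E\sum_jL_j^2\le(1-\veps)/(1+\theta)$. Take $J=\lceil\beta_n\rceil$. The sequence $\{\hat\pi_n\}$ is $\theta$-regular, and it is thin by the last paragraph of Section \ref{sec:two}. All its cycles have length at least $J\to\infty$. So Theorem \ref{thm:local} applies along a further subsequence with $\mathsf m=1$, and
\[
\lim_{R\to\infty}\lim_{n\to\infty}\P(y_1,y_2\text{ share a cycle of }\hat\pi_n)=\frac1{1+\theta}.
\]
Summing \eqref{eq:spectral} over the cycles of $\hat\pi_n$ bounds this probability by $\zeta^{2R}+\E\sum_jL_j^2$. This is a contradiction.

(c) Fix $\ell$. The probability that some walk of $r$ steps, starting within distance $\ell r$ of $x$, carries marks at increasing times is at most $(D+1)^{\ell r}(D\beta)^r/r!$. This tends to zero as $r\to\infty$. If there is no such walk, the event $\{|C(x)|\le\ell\}$ is determined by the marks within distance $(\ell+1)r$ of $x$. By local convergence and Chebyshev's inequality, the fraction of points in cycles longer than $\ell$ therefore converges in probability to the probability that $|C(o)|>\ell$ on $G$. Let $\ell\to\infty$. Theorem \ref{thm:global}(a) gives $m_n\to m(\beta)$ in probability, and Theorem \ref{thm:global}(b) completes the proof.
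\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spearman}]
Write $\beta=\beta_n$ and $d_x:=d(x,\pi_n(x))$. Use the Metropolis rates described after Definition \ref{def:regular}, so that (R1) and (R2) hold. They satisfy
\[
c(\{a,b\})\ge\exp\{-2\beta(d_a+d_b+1)\}.
\]
For (R3) it thus suffices to show that $\E(\beta d_o)^2$ is bounded. Bounding the normalizing constant below by the term of the identity permutation gives
\[
\E\exp\Big\{\frac\beta2\sum_xd_x^2\Big\}\le\Big(\Theta\sum_{r\ge0}D^re^{-\beta r^2/2}\Big)^n\le\Big(2\Theta e^{(1+\log D)^2/(2\beta)}\Big)^n.
\]
By Jensen's inequality, $\E(\beta d_o)^2\le2\beta\log(2\Theta)+(1+\log D)^2$. So the sequence is $\theta$-regular, and Theorem \ref{thm:global} applies on expanders.

For the last assertion, by \eqref{eq:square} it suffices to show that $m_n\to1$ in probability whenever $\beta_n\to0$. By Theorem \ref{thm:global}(a), this follows if $\cyc(\pi_n)/n\to0$ in probability.

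By transitivity, $N:=\sum_ye^{-\beta d(x,y)^2}$ does not depend on $x$, and $N\to\infty$. The matrix $A(x,y):=e^{-\beta d(x,y)^2}/N$ is doubly stochastic. By the Egorychev--Falikman theorem \cite{Egorychev}, its permanent is at least $n!/n^n\ge e^{-n}$. As in \cite{M}, we compare $\pi_n$ with a random map $Y$ whose values $Y(x)$ are independent with laws $A(x,\cdot)$. We get $\P_n(\pi)\le(e\Theta)^n\P(Y=\pi)$ for every permutation $\pi$.

Reveal the values of $Y$ one at a time. At each step, at most one value closes a cycle while keeping the map injective, and this value has probability at most $1/N$. Hence, for every $\eta>0$,
\[
\P_n(\cyc(\pi_n)\ge\eta n)\le(2e\Theta)^nN^{-\eta n}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mu}]
Let $\rho$ be the density, and let $G_n$ be the path on $[n]$. Write the sample as $(U_i,Y_i)$ with $U_1<\dots<U_n$, and let $V_1<\dots<V_n$ be the ordered values of the $Y_i$. We check the three conditions of Theorem \ref{thm:global} with $\theta=1$, and show that $m=1$.

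\emph{Regularity.} Take $\Omega_n=S_n$ and $c\equiv1$. Given the $U_i$, the $Y_i$ are independent with densities $\rho(U_i,\cdot)$. Exchanging $Y_i$ and $Y_{i+1}$ replaces $\pi_n$ by $\pi_nt_{i,i+1}$. So (R2) follows from
\[
\frac1n\sum_{i<n}\E\|\rho(U_i,\cdot)-\rho(U_{i+1},\cdot)\|_{L^1}\to0.
\]
This is clear if $\rho$ is replaced by a continuous function $\tilde\rho$, and the replacement changes the left hand side by at most $2\|\rho-\tilde\rho\|_{L^1}$.

\emph{Short cycles and thinness.} Fix $K$. By the previous step, the law of $(\pi_n,o)$ is asymptotically invariant when $\pi_n$ is multiplied on the right by a given permutation of $\{o,\dots,o+K-1\}$. So the permutation induced on this set is asymptotically uniform, and $\limsup_n\P(|C(o)|\le\ell)\le\ell/K$. Thus $|C(o)|\to\infty$ in probability. For fixed $r\ne0$ and $s\ge1$, the event $\pi_n^s(o)=o+r$ implies that $o+r$ lies in a cycle of $\pi_nt_{o,o+r}$ of length at most $s$. Its probability therefore tends to zero, and the same holds for negative $s$ by exchanging the two points. Thinness now reduces to the fact that the return probabilities of the walk on $\Z$ tend to zero.

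\emph{Expansion.} Let $\mu_n$ be the empirical measure of the sample. There is $\eta(\delta)$, tending to zero with $\delta$, such that with probability tending to one
\begin{align}\label{eq:ulln}
|\mu_n(A\times A')-\mu(A\times A')|\le\eta(\delta)
\end{align}
for all $A,A'$ which are unions of at most $\delta n+2$ intervals. Indeed, the number of such pairs with endpoints in $\frac1n\Z$ is $\exp\{O(\delta\log(1/\delta))n\}$, and Hoeffding's inequality applies to each of them. A general such set lies between two of these grid sets whose lengths differ by $O(\delta)$.

Suppose $S\subset[n]$ satisfies $\veps n\le|S|\le(1-\veps)n$ and $|\partial S|+|\pi_n(S)\setminus S|<\delta n$. With $U_0=V_0=0$, set
\[
A:=\bigcup_{i\in S}(U_{i-1},U_i],\qquad A':=\bigcup_{i\in S}(V_{i-1},V_i].
\]
On the event \eqref{eq:ulln} we have $\mu(A\times(A')^c)\le\delta+\eta(\delta)$. Also, for every $x\in[0,1]$, the lengths of $A\cap[0,x]$ and $A'\cap[0,x]$ are both within $2\eta(\delta)+1/n$ of $|S\cap[1,xn]|/n$.

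If the sequence were not expanding, then for some $\veps$ such sets would exist for all small $\delta$, with $n$ arbitrarily large. Along a sequence $\delta\to0$, the functions $1_A$ and $1_{A'}$ would then have a common weak-$*$ limit $f:[0,1]\to[0,1]$, with $\veps\le\int f\le1-\veps$. Since $\rho$ is integrable,
\[
\iint\rho(x,y)f(x)(1-f(y))\,dx\,dy=0.
\]
So $\mu(\{f>0\}\times\{f<1\})=0$. The set $F:=\{f>0\}$ has measure at least $\veps$. As the marginals are uniform, its measure is at most that of $\{f=1\}$, and hence at most $1-\veps$. But $\mu(F\times F^c)=0$, contrary to the hypothesis.

So Theorem \ref{thm:global} applies, and $m_n\to1$ in probability by its part (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{ppn}]
(a) Let $\tau_n$ have the Mallows law, proportional to $q^{\mathrm{Inv}(\tau_n)}$, where $\mathrm{Inv}$ counts inversions and $q\in(0,1)$ is fixed. Set $\pi_n(i):=\tau_n(i)+1$ modulo $n$. The Metropolis rate of the edge $\{i,i+1\}$ is $1$ or $q$, according to the order of $\tau_n(i)$ and $\tau_n(i+1)$. So the sequence is $1$-regular.

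Call $k$ a cut if $\tau_n([k])=[k]$. By \cite[Sections 2--4]{BB}, $\tau_n$ is the pattern of the first $n$ entries of an infinite permutation whose cuts form a renewal process with finite mean. So the cuts have positive density, and the gap between cuts which contains $o$ has tight length. The permutation $\pi_n$ crosses each cut exactly once, always in the same direction. Hence a single cycle crosses all the cuts, and every other cycle stays inside one gap.

(b) Divide $[n]$ into intervals with lengths between $\lfloor\sqrt n\rfloor$ and $2\lfloor\sqrt n\rfloor$, and let $\pi_n$ act uniformly and independently on each. The law is invariant under all but $O(\sqrt n)$ of the adjacent transpositions, so the sequence is $1$-regular with $c\equiv1$. Thinness and $|C(o)|\to\infty$ follow as in the proof of Corollary \ref{cor:mu}, and $L_1\le2/\sqrt n$.
\end{proof}

\end{document}
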